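\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.5in,8.6in},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\RK}{\mathcal{R}}
\newcommand{\oH}{\overline{H}}
\newcommand{\uH}{\underline{H}}
\newcommand{\Th}{\Theta_{\rm heat}}
\DeclareMathOperator{\tcap}{cap}
\DeclareMathOperator{\pcap}{Cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}
\title[Wiener criterion for the Porous Medium Equation]{A Wiener criterion for the Porous Medium Equation\\ on arbitrary space-time domains}
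\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Porous medium equation; Wiener criterion; thermal capacity; dual equation; Perron solutions; finite speed of propagation}
\subjclass[2020]{Primary: 35K65. Secondary: 35K20, 35B65, 31C45.}

\begin{abstract}
We characterize the regular boundary points for the Porous Medium Equation $\partial_t u=\Delta u^m$, $m>1$, on an arbitrary bounded open subset of space-time. For positive data, regularity is equivalent to the divergence of a family of Wiener series of thermal capacities, and does not depend on $m$. For nonnegative data exactly one further condition is needed, which is due to finite propagation: the capacitary potentials of the complement must reach the point. By means of the dual equation we give two-sided capacitary tests for this condition. When $1<m<2$ they reduce to a necessary and sufficient test in terms of thermal capacity, and we show that no such reduction holds when $m>3$.
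\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega$ be an arbitrary bounded open subset of $\R^{N+1}$, $N\ge1$, and let $m>1$. This paper concerns the Dirichlet problem for the Porous Medium Equation (PME):
\begin{equation}\label{PME}
\begin{cases}
\partial_t u=\Delta u^m & \text{in }\Omega\,,\\
u=f\ge0 & \text{on }\partial\Omega\,.
\end{cases}
\end{equation}
A boundary point is \emph{regular} if the generalized solutions of \eqref{PME} attain every continuous datum $f$ there. Our goal is a \emph{Wiener criterion}, that is, a necessary and sufficient condition for regularity in terms of the size of the complement of $\Omega$ near the point.

For the heat equation, Petrovski\u{\i} \cite{Pe} treated domains of revolution, and Evans and Gariepy \cite{EG} proved the analogue of Wiener's theorem. For linear equations with measurable coefficients, Lanconelli \cite{La} found a necessary series test and a sufficient one, which differ by the constant in a Gaussian weight. Very recently, Avelin and Parviainen \cite{AP} solved the problem for the $p$-parabolic equation, $p>2N/(N+1)$, by means of series of nonlinear capacitary potentials or of intrinsic capacities.

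Less is known for the PME, where constants cannot be added to solutions and the level $u=0$ plays a special role. Abdulla \cite{Ab1,Ab2} gave geometric sufficient conditions in noncylindrical domains. Perron's method was developed in \cite{KLL}, and a nonlinear capacity in \cite{AL}. The closest work to ours is that of Bj\"orn, Bj\"orn, Gianazza and Siljander \cite{BBGS}. For \emph{positive} data, they characterize regularity by the existence of families of barriers, and they show that on the lateral boundary of a \emph{cylinder} it amounts to the elliptic Wiener condition. To our knowledge, no capacitary characterization was available for general $\Omega$, even for positive data.

We show that two different mechanisms are involved. The first one is essentially linear. It is encoded in a family of Wiener series, condition \eqref{W} below, and it alone decides regularity for positive data (Theorem \ref{thm-pos}). The second one appears when $f$ may vanish somewhere, even far from the point under study. Solutions then have free boundaries, and the mass released by the complement of $\Omega$ may fail to arrive in time. Condition \eqref{P} rules this out, and regularity for nonnegative data is equivalent to \eqref{W} and \eqref{P} together (Theorem \ref{thm-nonneg}). In capacitary terms \eqref{P} is not a series but an upper density condition, which depends on $m$ (Theorem \ref{thm-cap}). For instance, the tip of the paraboloid $\{|x|^2<-t<1\}$ is regular for positive data and \emph{irregular} for nonnegative ones.

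Our analysis of \eqref{P} takes its main idea from the work of Berchio, Bonforte, Grillo and Muratori \cite{BBGM} on the fractional PME on manifolds, which builds on \cite{BV}; see also \cite{Pi1}. There, the equation is replaced by its \emph{dual} form, according to which $\int u^m\rd t$ is the Green potential of the mass lost by $u$. Time monotonicity then leads to smoothing effects for data in weighted spaces. A capacitary potential solves the PME with a source whose distribution in time is unknown, so that time monotonicity is lost. In the dual equation, however, the source appears only through its time integral. Hence the dual function can only increase if all the mass is released in advance, and after this operation a weighted smoothing effect applies (Lemma \ref{lem-dual}). This estimate yields both the lower and the upper bound for the positivity set of a potential.

Two limitations should be stated. For $m\ge2$ our criterion for nonnegative data is exact when phrased through potentials, but its translation into capacities leaves a gap between two constants. Moreover, we do not prove that the upper and lower Perron solutions coincide; the results apply to both.

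Section \ref{sec-main} contains the definitions and the main results. Section \ref{sec-cap} constructs potentials and compares capacities, and Section \ref{sec-dual} is devoted to the dual equation and to Theorem \ref{thm-cap}. Theorems \ref{thm-pos} and \ref{thm-nonneg} are proved in Section \ref{sec-proofs}. Section \ref{sec-ex} deals with special domains, and Section \ref{sec-open} collects some open questions.

\section{Preliminaries and statements of the main results}\label{sec-main}

\subsection{Notation}
Points of $\R^{N+1}$ are written $\xi=(x,t)$. The boundary point under study is always the origin $0\in\partial\Omega$. With $B_r=\{|x|<r\}$, we set
\[
E:=\R^{N+1}\setminus\Omega\,,\quad Q_\rho:=B_\rho\times(-\rho,\rho)\,,\quad S(r,\tau):=\overline B_r\times[-2\tau,-\tau]\,,\quad \tau_k:=2^{-k},
\]
\[
\vartheta:=\frac1{2+N(m-1)}\,,\qquad \kappa:=N+\frac2{m-1}=\frac1{(m-1)\vartheta}\,.
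\]
The fundamental solution of $\partial_t-\alpha\Delta$ is $\Gamma_\alpha$. A function $\mu\ge0$ on $\R^{N+1}$ is identified with the measure $\mu\rd x\rd t$, and $|\mu|$ is its total mass. The letters $c,C$ denote positive constants which may vary within a proof.

\subsection{Classical tools}\label{sec-tools}
For a compact set $K\subset\R^{N+1}$, let $\tcap_\alpha(K)$ be the largest mass of a measure $\nu\ge0$ on $K$ with $\Gamma_\alpha*\nu\le1$. The \emph{thermal capacity} is $\tcap:=\tcap_1$. We refer to \cite{Wa} for the following facts. The capacity is monotone and continuous along decreasing sequences of compact sets. It does not change if $\Gamma_\alpha$ is replaced by the backward kernel. The equilibrium potential equals $1$ in the interior of $K$. Finally, $\tcap(G\times\{t\})$ is the Lebesgue measure of $G$, and $\tcap(S(r,\tau))\le C(r+\sqrt\tau)^N$ by scaling. Given an open set $O\supset K$ and $\varepsilon>0$, by mollifying the equilibrium measure of a small neighbourhood of $K$ we obtain $\nu$ such that
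\begin{equation}\label{smooth-eq}
0\le\nu\in C_c^\infty(O)\,,\qquad \chi_K\le\Gamma_\alpha*\nu\le1\,,\qquad \tcap_\alpha(K)\le|\nu|\le\tcap_\alpha(K)+\varepsilon\,.
\end{equation}
The same holds for the backward kernel.

If $A(x,t)$ is measurable and $\Lambda^{-1}\le A\le\Lambda$, the fundamental solution $\Gamma^A$ of $\partial_t-\dive(A\nabla\,\cdot\,)$ has unit mass, represents bounded solutions and satisfies Aronson's bounds \cite{Ar}:
\begin{equation}\label{aronson}
C^{-1}\,\Gamma_{1/L}(\xi-\xi')\le\Gamma^A(\xi,\xi')\le C\,\Gamma_L(\xi-\xi')\,,
\end{equation}
where $C,L$ depend only on $N,\Lambda$.

As for the PME, we freely use the comparison principle in cylinders, and the interior equicontinuity and energy estimates for bounded solutions \cite{Va}. We also need two estimates for a bounded, continuous solution $u\ge0$ in $\R^N\times[0,T]$, with constants depending only on $N,m$. The first is the Aronson-Caffarelli inequality \cite{AC}:
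\begin{equation}\label{AC}
\int_{B_r}u(x,0)\rd x\le C\left(r^\kappa\,T^{-\frac1{m-1}}+T^{\frac N2}\,u(0,T)^{\frac1{2\vartheta}}\right)\qquad\forall r>0\,.
\end{equation}
To state the second, fix $\zeta\in C_c^\infty(B_2)$ with $\chi_{B_1}\le\zeta\le1$, let $\zeta_R(x):=\zeta(x/R)$, and for $g\ge0$ put
\[
[g]_r:=\sup_{R\ge r}R^{-\kappa}\int_{\R^N}g\,\zeta_R\rd x\,.
\]
The weighted smoothing effect of B\'enilan, Crandall and Pierre (\cite{BCP}, \cite[Chapter 12]{Va}) asserts that, if $0<t\le c\,[u(\cdot,0)]_r^{1-m}$, then
\begin{equation}\label{BCP}
[u(\cdot,t)]_r\le C\,[u(\cdot,0)]_r\,,\qquad \|u(\cdot,t)\|_{L^\infty(B_R)}\le C\,\frac{R^{\frac2{m-1}}}{t^{N\vartheta}}\,[u(\cdot,0)]_r^{2\vartheta}\qquad\forall R\ge r\,.
\end{equation}
It is usually stated for $r\ge1$, and it holds for all $r>0$ by scaling.

\subsection{Perron solutions and capacitary potentials}
As in \cite{KLL,BBGS}, a function is \emph{parabolic} if it is a nonnegative, continuous, local weak solution of the PME. A lower semicontinuous function $v:\Omega\to[0,\infty]$, finite on a dense set, is \emph{superparabolic} if the following holds in every smooth cylinder compactly contained in $\Omega$: a parabolic function which is continuous on the closure, and lies below $v$ on the parabolic boundary, lies below $v$ inside. \emph{Subparabolic} functions are upper semicontinuous, take values in $[0,\infty)$ and satisfy the reverse comparison. Smooth positive supersolutions are superparabolic, and similarly for subsolutions. For $0\le f\in C(\partial\Omega)$ we set
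\begin{align*}
\oH f&:=\inf\left\{v\text{ superparabolic}:\ \liminf v>f\text{ at every point of }\partial\Omega\right\},\\
\uH f&:=\sup\left\{w\text{ bounded, subparabolic}:\ \limsup w\le f\text{ at every point of }\partial\Omega\right\}.
\end{align*}
The strict comparison principle of \cite{BBGS} states that a subparabolic $w$ and a superparabolic $v$ satisfy $w\le v$ in $\Omega$, provided $\limsup w<\liminf v$ at every boundary point. Therefore $\uH f\le\oH f$.

\begin{defi}
The origin is \emph{regular} if $\uH f(\xi)$ and $\oH f(\xi)$ tend to $f(0)$ as $\Omega\ni\xi\to0$, for every continuous $f\ge0$. It is \emph{positively regular} if this holds for every continuous $f>0$.
\end{defi}

For $f>0$, the envelopes defined by strict or nonstrict inequalities all lie between $\uH(f-\varepsilon)$ and $\oH f$. Positive regularity is thus the notion studied in \cite{BBGS}.

\begin{defi}
Let $K\subset\R^{N+1}$ be compact and $\lambda>0$. A smooth bounded function $v$ on $\R^{N+1}$ is \emph{admissible} if $\partial_tv\ge\Delta v^m$, $\inf v>0$ and $v>\lambda$ on $K$. The \emph{potential} $\RK_K^\lambda$ is the pointwise infimum of the admissible functions. The \emph{capacity at height $\lambda$} is the mass released by $K$:
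\[
\pcap_\lambda(K):=\int_{\R^N}\RK_K^\lambda(x,t)\rd x\qquad\text{for any time $t$ later than $K$}\,.
\]
\end{defi}

This is a whole-space variant of the capacity in \cite{AL}. The integral is finite and independent of $t$ by Lemma \ref{lem-pot}. Clearly $\RK^\lambda_K\le\lambda$, with equality on $K$, and $\RK_K^\lambda$ is nondecreasing in $K$ and in $\lambda$.

\subsection{Main results}
For $\beta>0$ define
\[
w_k(\beta):=\sup_{r>0}\ e^{-\beta r^2/\tau_k}\,\frac{\tcap(E\cap S(r,\tau_k))}{\tau_k^{N/2}}\,.
\]
Our two conditions are
\begin{equation}\tag{W}\label{W}
\sum_{k=1}^\infty w_k(\beta)=\infty\qquad\text{for every }\beta>0\,,
\end{equation}
\begin{equation}\tag{P}\label{P}
\text{for all $\lambda,\rho>0$ there is a compact $K\subset E\cap Q_\rho\cap\{t<0\}$ with }\RK_K^\lambda(0)>0\,.
\end{equation}

\begin{thm}[Wiener criterion for positive data]\label{thm-pos}
Let $m>1$. The following are equivalent:
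\begin{itemize}
\item[(a)] the origin is positively regular;
\item[(b)] $\liminf_{\xi\to0}\uH f(\xi)\ge f(0)$ for every continuous $f>0$;
\item[(c)] $\limsup_{\xi\to0}\oH f(\xi)\le f(0)$ for every continuous $f>0$;
\item[(d)] condition \eqref{W} holds.
\end{itemize}
\end{thm}

\begin{thm}[Wiener criterion for nonnegative data]\label{thm-nonneg}
Let $m>1$. The origin is regular if and only if both \eqref{W} and \eqref{P} hold. If one of them fails, there is a continuous $f\ge0$ such that $\liminf_{\xi\to0}\oH f(\xi)<f(0)$.
\end{thm}

In order to test \eqref{P}, we introduce the upper densities
\[
\Theta_\lambda:=\limsup_{r,\tau\to0}\frac\tau{r^2}\left(\frac{\pcap_\lambda(E\cap S(r,\tau))}{r^N}\right)^{m-1},\qquad
\Th:=\limsup_{r,\tau\to0}\frac\tau{r^2}\left(\frac{\tcap(E\cap S(r,\tau))}{r^N}\right)^{m-1},
\]
where $r$ and $\tau$ tend to zero independently.

\begin{thm}[Capacitary form of \eqref{P}]\label{thm-cap}
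Let $m>1$. There exist $c_0,C_0>0$, depending only on $N,m$, such that
\begin{equation}\label{chain}
\Th=\infty\quad\Longrightarrow\quad\inf_{\lambda>0}\Theta_\lambda>C_0\quad\Longrightarrow\quad\eqref{P}\quad\Longrightarrow\quad\inf_{\lambda>0}\Theta_\lambda\ge c_0\,.
\end{equation}
If $1<m<2$ the four statements are equivalent. In that range, the origin is therefore regular if and only if \eqref{W} holds and $\Th=\infty$.
\end{thm}

Some restriction on $m$ in the last assertion is unavoidable.

\begin{prop}\label{prop-ex}
For every $m>3$ there is a bounded open set for which the origin is regular and $\Th<\infty$.
\end{prop}

For the two classical families of domains, the criterion is explicit for all $m>1$.

\begin{cor}[Petrovski\u{\i}'s problem]\label{cor-pet}
Let $\Omega=\{|x|<\psi(t),\ -1<t<0\}$, where $\psi$ is positive, bounded and continuous, and $\psi(0^-)=0$. Put $\psi_k:=\min_{[-2\tau_k,-\tau_k]}\psi$ for $k\ge2$. The origin is positively regular if and only if $\sum_k e^{-\beta\psi_k^2/\tau_k}=\infty$ for every $\beta>0$. It is regular if and only if
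\[
\liminf_{t\to0^-}\frac{\psi(t)}{\sqrt{-t}}=0\,.
\]
\end{cor}

\begin{cor}[Cylinders]\label{cor-cyl}
Let $\Omega=G\times(t_1,t_2)$, with $0\in\partial G$ and $t_1<0<t_2$. Then \eqref{W} implies \eqref{P}, so that regularity and positive regularity coincide.
\end{cor}

\begin{rem}
\begin{itemize}
\item By Theorem \ref{thm-pos}, upper and lower regularity for positive data are equivalent, and neither depends on $m$.
\item The series in \eqref{W} are of the type introduced in \cite{La}. In the linear theory, the loss in the Gaussian constant prevents such tests from being exact. Here the diffusivity $mu^{m-1}$ takes all positive values, so that every $\beta$ is needed and the loss is harmless.
\item The implications \eqref{chain} are a counterpart, for obstacles in space-time, of the waiting time criterion for initial data \cite{AC,Al}.
\end{itemize}
\end{rem}

\section{Potentials and capacity estimates}\label{sec-cap}

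\subsection{Penalized problems}\label{sec-pen}
Given $0\le V\in C_c^\infty(\R^{N+1})$ and two distinct numbers $a,b>0$, let $U=U[V;a,b]$ be the bounded solution of
\begin{equation}\label{pen}
\partial_tU=\Delta U^m+V\,(b-U)\quad\text{in }\R^{N+1},\qquad U=a\quad\text{for }t\ll0\,.
\end{equation}
The problem is uniformly parabolic on the interval between $a$ and $b$. By the classical theory \cite{LSU}, $U$ is smooth and takes values in that interval. Moreover $U-a$ and $\nabla U$ decay exponentially in $x$, locally uniformly in $t$. We call $\mu=\mu[V;a,b]:=V|b-U|$ the \emph{source} of $U$.

We record two consequences of the comparison principle. First, $|b-U|$ decreases when $V$ increases. Hence, for every smooth $0\le\chi\le1$,
\begin{equation}\label{local}
\iint\chi\,\mu[V;a,b]\rd x\rd t\le\big|\mu[\chi V;a,b]\big|\,.
\end{equation}
Second, given a compact set $K$, an open set $O\supset K$ and $0<\eta<|b-a|$, there is $V$ supported in $O$ such that $|b-U|\le\eta$ on $K$. Indeed, let $a<b$. Take a smooth function with values in $[a,b-\eta]$, equal to $b-\eta$ on $K$ and to $a$ outside a compact subset of $O$. It is a subsolution of \eqref{pen} as soon as $V$ is large on that subset. The case $a>b$ is symmetric.

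We say that $V_n$ \emph{shrinks to} $K$ if each neighbourhood of $K$ contains $\supp V_n$ for large $n$. In that case, let $F$ be closed, and let $\chi_n$ be a cutoff equal to $1$ on $F$ and supported within distance $1/n$ of $F$. By compactness,
\begin{equation}\label{shrink}
\chi_nV_n\ \text{ shrinks to }\ K\cap F\,.
\end{equation}

\subsection{Comparison between sources and thermal capacity}
The next lemma is an energy argument in the spirit of \cite{Pi2}. The explicit constant in \eqref{mass-up} is the origin of the condition $m<2$.

\begin{lem}\label{lem-mass}
Let $a<b$ be real numbers and let $D$ be smooth and positive on $[a,b]$. Let $U:\R^{N+1}\to[a,b]$ be a smooth solution of $\partial_tU=\dive(D(U)\nabla U)+\mu$, with $0\le\mu\in C_c^\infty(\R^{N+1})$ and $U=a$ for $t\ll0$. Then
\begin{equation}\label{mass-up}
|\mu|\le\tcap(\supp\mu)\int_a^b\left(D+D^{-1}\right)\rd s\,.
\end{equation}
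If $a\le\ell_1<\ell_2<b$ and $K\subset\{U>\ell_2\}$ is compact, then
\begin{equation}\label{mass-low}
\tcap(K)\le C\,|\mu|\,,
\end{equation}
where $C$ depends only on $\ell_2-\ell_1$ and on an upper bound for $\int_{\ell_1}^b(D+D^{-1})\rd s$.
\end{lem}
\begin{proof}
Let $g\ge0$ be continuous. Testing the equation with $\int_a^Ug\rd s$ gives
\begin{equation}\label{energy}
\iint g(U)\,D(U)\,|\nabla U|^2\le|\mu|\int_a^bg\rd s\,.
\end{equation}
Let $\nu$ be as in \eqref{smooth-eq} for the backward heat kernel, and let $\phi$ be its potential. Thus $-\partial_t\phi-\Delta\phi=\nu$, $0\le\phi\le1$ and $\iint|\nabla\phi|^2\le|\nu|$. For smooth $F$ with $F(a)=0$, integration by parts yields
\begin{equation}\label{ident}
\iint F(U)\,\nu=\iint\phi F'(U)\,\mu-\iint\phi F''(U)D(U)|\nabla U|^2+\iint F'(U)\,(1-D(U))\,\nabla U\cdot\nabla\phi\,.
\end{equation}
By \eqref{energy}, the last integral is at most $(J|\mu||\nu|)^{1/2}$ in absolute value, where $J:=\int_a^b(F')^2(1-D)^2D^{-1}\rd s$.

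Choose $F(s)=s-a$, and $\nu$ associated with $\supp\mu$. We get $|\mu|\le(b-a)|\nu|+\frac12|\mu|+\frac12J|\nu|$. Since $2+(1-D)^2/D=D+D^{-1}$, estimate \eqref{mass-up} follows as $\varepsilon\to0$ in \eqref{smooth-eq}.

Next choose $\nu$ associated with $K$ and $O=\{U>\ell_2\}$. Take a convex $F$ which vanishes for $s\le\ell_1$, with $0\le F'\le1$ and $F(\ell_2)\ge(\ell_2-\ell_1)/2$. Then \eqref{ident} gives $\frac12(\ell_2-\ell_1)|\nu|\le|\mu|+(J|\mu||\nu|)^{1/2}$, whence \eqref{mass-low}.
\end{proof}

Applying \eqref{mass-low} with $D\equiv\alpha$ to the potentials in \eqref{smooth-eq}, we recover the known inequality
\begin{equation}\label{cap-alpha}
\tcap(K)\le C(\alpha)\,\tcap_\alpha(K)\,.
\end{equation}
Now let $a,b>0$ be fixed, let $V_n$ shrink to $K$ and let $\mu_n=\mu[V_n;a,b]$. From \eqref{local}, \eqref{shrink} and \eqref{mass-up}, the latter applied to $-U$ if $a>b$, we deduce
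\begin{equation}\label{local-heat}
\limsup_{n\to\infty}\mu_n(F)\le C(a,b,m)\,\tcap(K\cap F)\qquad\text{for every closed }F\,.
\end{equation}

\subsection{Basic properties of potentials}
A sequence $U_n=U[V_n;a_n,b_n]$, with sources $\mu_n$, is \emph{subordinate} to $(K,\lambda)$ if $V_n$ shrinks to $K$, $a_n<\lambda<b_n$, $a_n\to0$ and $b_n\to\lambda$. It is \emph{exact} if in addition $U_n>\lambda$ on $K$. Exact sequences exist by Subsection \ref{sec-pen}.

\begin{lem}\label{lem-pot}
Let $K$ be compact, $\lambda>0$ and $\RK:=\RK_K^\lambda$.
\begin{itemize}
\item[(i)] Subordinate sequences satisfy $\limsup_nU_n\le\RK$. Exact sequences satisfy $U_n\ge\RK$ and $U_n\to\RK$ everywhere. The function $\RK$ vanishes at times earlier than $K$ and is parabolic in $\R^{N+1}\setminus K$.
\item[(ii)] There is $C_*=C_*(N,m)$ with the following property. If $|x-x_0|^2\ge C_*\lambda^{m-1}(t_0-t)$ for all $(x,t)\in K$ with $t<t_0$, then $\RK(x_0,t)=0$ for all $t<t_0$.
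\item[(iii)] Exact sequences satisfy $|\mu_n|\to\pcap_\lambda(K)$, and $\limsup_n\mu_n(F)\le\pcap_\lambda(K\cap F)$ for every closed $F$.
\item[(iv)] One has $\pcap_\lambda(K)\ge c(\lambda,m)\tcap(K)$. If $m<2$, then also
\[
\pcap_\lambda(K)\le\left(\lambda^m+\frac{\lambda^{2-m}}{m(2-m)}\right)\tcap(K)\,.
\]
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $v$ be admissible. For large $n$ we have $\inf v>a_n$, and $v\ge b_n$ on $\supp V_n$. Thus $v$ is a supersolution of \eqref{pen} and $U_n\le v$. This proves the first claim. The members of an exact sequence are admissible, which proves the second. The remaining ones follow from the interior estimates for the PME.

(ii) We compare with the explicit solution
\[
Z(x,t):=\left(\frac{(m-1)\vartheta}{2m}\,\frac{|x-x_0|^2}{t_0-t}\right)^{\frac1{m-1}},\qquad t<t_0\,.
\]
Choose $C_*$ so that $Z>2^{1/(m-1)}\lambda$ on $K\cap\{t<t_0\}$. Let $s_0<t_0$ be earlier than $K$ and put $s_i:=t_0-2^{-i}(t_0-s_0)$. Let $G_i$ be the ball $\{Z(\cdot,s_i)<\lambda\}$. The closure of $G_i\times(s_i,s_{i+1})$ does not meet $K$, and $Z\ge\lambda\ge\RK$ for $x\notin G_i$, $s_i\le t<t_0$. Comparison in these cylinders, one after the other, gives $\RK\le Z$ for $t<t_0$.

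(iii) Let $T$ be later than $K$. By (ii), there is a ball $B$ such that $K\subset B\times\R$ and $\RK(x,t)=0$ for $x\notin B$, $t\le T$. Let $0\le\varphi\in C_c^\infty(\R^N)$ be equal to $1$ on $B$, and let $T_0$ be earlier than $K$. For a subordinate sequence and large $n$,
\[
|\mu_n|=\int_{\R^N}\big(U_n(x,T)-a_n\big)\varphi\rd x-\int_{T_0}^T\!\int_{\R^N}U_n^m\,\Delta\varphi\rd x\rd t\,.
\]
By (i) and boundedness, the last term vanishes in the limit and $\limsup_n|\mu_n|\le\int\RK(x,T)\rd x$. For exact sequences $|\mu_n|$ converges to this integral. The bound on $\mu_n(F)$ follows from \eqref{local}, because $U[\chi_nV_n;a_n,b_n]$ is subordinate to $(K\cap F,\lambda)$ by \eqref{shrink}.

(iv) Apply Lemma \ref{lem-mass} to an exact sequence, with $D(s)=ms^{m-1}$, $\ell_1=\lambda/2$ and $\ell_2=\lambda$, and use (iii).
\end{proof}

\section{The dual equation and the positivity of potentials}\label{sec-dual}
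In this section all constants depend only on $N$ and $m$.

\subsection{The fundamental estimate}
Let $U=U[V;a,b]$ with $a<b$, so that $\partial_tU=\Delta U^m+\mu$. The dual function $W(x,t):=\int_{t_0}^tU^m\rd s$ satisfies
\begin{equation}\label{dual}
-\Delta W(\cdot,t)=U(\cdot,t_0)+\int_{t_0}^t\mu\rd s-U(\cdot,t)\,,\qquad\partial_tW=U^m.
\end{equation}
We use \eqref{dual} to show that little mass is displaced in a short time, no matter when the source releases it.

\begin{lem}\label{lem-dual}
There exist $c_1,C_1>0$ such that the following holds. Let $t_0<t_1$, $r>0$, and
\[
g:=U(\cdot,t_0)+\int_{t_0}^{t_1}\mu\rd s\,,\qquad\omega:=(t_1-t_0)\,[g]_r^{m-1}.
\]
If $\omega\le c_1$, then
\[
\left|\int_{\R^N}\big(U(x,t_1)-g(x)\big)\,\zeta_R\rd x\right|\le C_1\,\omega^{2\vartheta}\,[g]_r\,R^\kappa\qquad\forall R\ge r\,.
\]
\end{lem}
\begin{proof}
Let $\tilde u$ be the smooth bounded solution of the PME with $\tilde u(\cdot,t_0)=g$, and let $\widetilde W:=\int_{t_0}^t\tilde u^m\rd s$. By \eqref{dual}, the function $Y:=W-\widetilde W$ satisfies
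\[
\Delta Y=U-\tilde u+\int_t^{t_1}\mu\rd s\ge U-\tilde u\qquad\text{for }t_0\le t\le t_1\,.
\]
We can write $U^m-\tilde u^m=q\,(U-\tilde u)$ with $q$ nonnegative and bounded. Hence $\partial_tY\le q\,\Delta Y$. Since $Y$ is bounded and vanishes at $t_0$, the maximum principle gives $0\le W\le\widetilde W$.

Now $U(\cdot,t_1)-g=\Delta W(\cdot,t_1)$. By \eqref{BCP}, the quantity to be estimated is therefore at most
\[
\frac C{R^2}\int_{t_0}^{t_1}\!\int_{B_{2R}}\tilde u^m\rd x\rd t\le\frac C{R^2}\int_0^{t_1-t_0}\left(\frac{R^{\frac2{m-1}}\,[g]_r^{2\vartheta}}{t^{N\vartheta}}\right)^{m-1}[g]_r\,R^\kappa\rd t\,.
\]
The claim follows because $1-N(m-1)\vartheta=2\vartheta$.
\end{proof}

\subsection{Lower and upper bounds for the positivity set}

\begin{prop}\label{prop-reach}
There is $C_0>0$ such that, if $K\subset S(r,\tau)$ is compact and $\tau\pcap_\lambda(K)^{m-1}>C_0\,r^{1/\vartheta}$, then $\RK_K^\lambda(0)>0$.
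\end{prop}
\begin{proof}
Let $H>0$ and an integer $j\ge2$ be constants to be chosen, and put $C_0:=Hj^{m-1}$. Cut $[-2\tau,-\tau]$ into $j$ equal closed intervals. By Lemma \ref{lem-pot}(iii), the capacities of the corresponding parts of $K$ add up to at least $\pcap_\lambda(K)$. So one of them, $K'\subset\overline B_r\times[s,s+\tau/j]$, has capacity $M:=\pcap_\lambda(K')\ge\pcap_\lambda(K)/j$. Define $\varrho$ by $\tau M^{m-1}=H\varrho^{1/\vartheta}$; then $\varrho>r$.

Let $U_n$ be exact for $(K',\lambda)$. We apply Lemma \ref{lem-dual} with radius $\varrho$, $t_0=s-\tau/j$ and $t_1=s+2\tau/j\le-\tau/2$. For large $n$ the source is supported in $B_\varrho\times(t_0,t_1)$. Hence
\[
\int g_n\,\zeta_\varrho\rd x\to M\,,\qquad[g_n]_\varrho\to M\varrho^{-\kappa},\qquad\omega_n\to\frac{3H}j\,.
\]
If $j$ is large in terms of $H$, we obtain $\int_{B_{2\varrho}}\RK_{K'}^\lambda(x,t_1)\rd x\ge M/2$.

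The potential $\RK^\lambda_{K'}$ is parabolic for $t\ge t_1$. If it vanished at the origin, \eqref{AC} would give
\[
\frac M2\le C\varrho^\kappa\,\tau^{-\frac1{m-1}}=C\,H^{-\frac1{m-1}}M\,,
\]
with $C$ independent of $H$ and $j$. This is false for $H$ large. Thus $\RK_K^\lambda(0)\ge\RK_{K'}^\lambda(0)>0$.
\end{proof}

\begin{prop}\label{prop-wait}
There is $\varepsilon_0>0$ such that, if $K\subset\{-1<t<0\}$ is compact and
\[
\pcap_\lambda(K\cap S(r,\tau_k))\le\varepsilon_0\,r^\kappa\,\tau_k^{-\frac1{m-1}}\qquad\text{for all $r>0$ and $k\ge1$}\,,
\]
then $\RK_K^\lambda(0)=0$.
\end{prop}
\begin{proof}
Let $U_n$ be exact for $(K,\lambda)$ and fix $r>0$. Let $g_{n,k}$ be the function $g$ of Lemma \ref{lem-dual} for $U_n$ and the interval $[-2\tau_k,-\tau_k]$. Set
\[
y_k:=\limsup_{n\to\infty}\tau_k^{\frac1{m-1}}\,[U_n(\cdot,-\tau_k)]_r\,,\qquad \sigma_k:=\limsup_{n\to\infty}\tau_k^{\frac1{m-1}}\,[g_{n,k}]_r\,.
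\]
Since $U_n(\cdot,-1)=a_n\to0$ and $\kappa>N$, we have $y_0=0$. Moreover
\[
\left[\int_{-2\tau_k}^{-\tau_k}\mu_n\rd t\right]_r\le4^\kappa\,\sup_{i\ge1}\,(2^ir)^{-\kappa}\,\mu_n\big(S(2^ir,\tau_k)\big)\,.
\]
The sources are supported in a fixed ball, so only finitely many $i$ matter. Lemma \ref{lem-pot}(iii) and Lemma \ref{lem-dual} then give, respectively,
\[
\sigma_k\le2^{-\frac1{m-1}}\,y_{k-1}+4^\kappa\varepsilon_0\,,\qquad y_k\le\sigma_k\left(1+C_1\sigma_k^{2\vartheta(m-1)}\right)\quad\text{if }\sigma_k^{m-1}<c_1\,.
\]
Fix $\bar\sigma>0$ so small that $\bar\sigma^{m-1}<c_1$ and $q:=2^{-1/(m-1)}\big(1+C_1\bar\sigma^{2\vartheta(m-1)}\big)<1$. With $\varepsilon_0:=4^{-\kappa}(1-q)\bar\sigma$, induction shows that $\sigma_k\le\bar\sigma$ and $y_k\le C$ for every $k$. Consequently
\[
\int_{B_r}\RK_K^\lambda(x,-\tau_k)\rd x\le C\,r^\kappa\,\tau_k^{-\frac1{m-1}}\qquad\text{for all $r>0$ and $k\ge1$}\,.
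\]
The potential is continuous near the origin. Dividing by $r^N$ and letting $r\to0$, we find $\RK^\lambda_K(0,-\tau_k)=0$ for large $k$. It remains to let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-cap}}
If $\Th=\infty$, then $\Theta_\lambda=\infty$ for every $\lambda$ by Lemma \ref{lem-pot}(iv). The second implication in \eqref{chain} is Proposition \ref{prop-reach}, applied to $K=E\cap S(r,\tau)$ with suitable small $r,\tau$.

For the third, let $c_0:=\varepsilon_0^{m-1}$ and suppose that $\Theta_\lambda<c_0$ for some $\lambda$. Then there is $\rho\in(0,1)$ such that $\pcap_\lambda(E\cap S(r,\tau))\le\varepsilon_0r^\kappa\tau^{-1/(m-1)}$ for $r,\tau\le\rho$. Every compact subset of $E\cap Q_\rho\cap\{t<0\}$ thus satisfies the assumption of Proposition \ref{prop-wait}, and \eqref{P} fails.

Finally, if $m<2$ and $\Th<\infty$, Lemma \ref{lem-pot}(iv) shows that $\Theta_\lambda\to0$ as $\lambda\to0$. This closes the chain of implications. The assertion on regularity then follows from Theorem \ref{thm-nonneg}, whose proof does not use the present theorem. \qed

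\section{Proof of Theorems \ref{thm-pos} and \ref{thm-nonneg}}\label{sec-proofs}
We begin with a linear estimate. It is a version of the sufficiency test of \cite{La}. We prove it in the form we need, in which uniformity with respect to the coefficient is essential.

\begin{lem}\label{lem-lin}
Assume \eqref{W}. Given $\Lambda\ge1$, $\rho>0$ and $\eta\in(0,1)$, there is a neighbourhood $\mathcal N$ of the origin with the following property. Let $A$ and $z$ be smooth in $Q_\rho$, with
\[
\Lambda^{-1}\le A\le\Lambda\,,\qquad z\le1\,,\qquad\partial_tz\le\dive(A\nabla z)\,,\qquad z\le\eta\ \text{ on }E\cap Q_\rho\cap\{t<0\}\,.
\]
Then $z\le3\eta$ in $\mathcal N$.
\end{lem}
\begin{proof}
Extend $A$ by $1$ outside $Q_\rho$. No constant below depends on $A$ or $z$. We first localize. Let
\[
h(x,t):=\int_{B_{\rho/2}}\Gamma^A\big((x,t),(y,-\delta)\big)\rd y\,,\qquad|t|<\delta\,.
\]
By \eqref{aronson} we can fix $\delta<\rho$ so that $h\le1/2$ for $|x|\ge3\rho/4$ and $1-h\le\eta/2$ for $|x|\le\rho/4$. Then $\tilde z:=(z-\eta-2(1-h))_+$, extended by zero, is a continuous weak subsolution in $\R^N\times(-\delta,\delta)$. It takes values in $[0,1]$ and vanishes on $E\cap\{-\delta<t<0\}$. Since $z\le\tilde z+2\eta$ near the origin, it suffices to prove that $\tilde z\le\eta$ there.

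Fix $k_0$ with $4\tau_{k_0}<\delta$ and let $J>k_0$. Suppose that $\tilde z(\xi)>\eta$ at a point $\xi=(x,t)$ with $|x|^2\le\tau_J$ and $|t|\le\tau_J/4$. The function
\[
\pi(s):=\int_{\R^N}\Gamma^A\big(\xi,(y,s)\big)\,\tilde z(y,s)\rd y\,,\qquad-\delta<s<t\,,
\]
is nonincreasing, and $\eta\le\pi\le1$.

Let $\tau=\tau_k$ with $k_0\le k\le J$, let $r>0$, and put $K:=E\cap S(r,\tau)$. From $\pi(-4\tau)\ge\eta$ and the upper bound in \eqref{aronson} we get
\[
\int_{B_{C\sqrt\tau}}\tilde z(y,-4\tau)\rd y\ge c\,\tau^{N/2}.
\]
Let $v$ be the bounded solution of the linear equation which equals $\tilde z$ at time $-4\tau$. By the lower bound in \eqref{aronson}, $v\ge\ell:=c\,e^{-Cr^2/\tau}$ on $S(r,\tau)$. So $v-\tilde z$ is a nonnegative continuous supersolution, and it is at least $\ell$ on $K$.

By \eqref{aronson} and \eqref{cap-alpha}, a fixed multiple $\nu$ of the equilibrium measure of $K$ for $\Gamma_L$ satisfies
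\[
p:=\int\Gamma^A(\cdot,\xi')\rd\nu(\xi')\le\frac12\,,\qquad|\nu|\ge c\tcap(K)\,.
\]
The bounded function $(\ell p-v+\tilde z)_+$ vanishes near $K$, so it is a subsolution. It also vanishes at time $-4\tau$. Hence $v-\tilde z\ge\ell p$. We integrate this inequality at time $-\tau/2$ against $\Gamma^A(\xi,\cdot)$, and use \eqref{aronson} once more:
\[
\pi(-4\tau)-\pi(-\tau/2)\ge\ell\,p(\xi)\ge c\,e^{-\beta r^2/\tau}\,\tau^{-N/2}\tcap(K)\,.
\]
Here $c$ and $\beta$ depend only on $N,\Lambda,\eta$. Taking the supremum over $r$ and summing over $k$, we obtain $c\sum_{k=k_0}^Jw_k(\beta)\le3$. By \eqref{W} this is impossible for a suitably large $J$, which determines $\mathcal N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-pos}}
Since $\uH f\le\oH f$, statement (a) is equivalent to (b) and (c) together. We show that (b) and (c) both hold under \eqref{W}, and both fail otherwise.

\smallskip
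\noindent\textbf{Sufficiency of \eqref{W}.} We prove (b). Let $0<a<\min f$ and $a<b<f(0)$, and choose $\rho$ so that $f>b$ on $\partial\Omega\cap\overline Q_\rho$. For $\delta<\rho/2$ put
\begin{equation}\label{defK}
K:=E\cap\big(\overline B_{\rho/2}\times[-\delta,0]\big)\,.
\end{equation}
Take $V_n$ shrinking to $K$, supported in $B_{3\rho/4}\times(-2\delta,\delta)$, such that $U_n:=U[V_n;a,b]\to b$ uniformly on $K$.

Let $\varphi:\R^N\to[a,b]$ be smooth, equal to $b$ on $B_{3\rho/4}$ and to $a$ outside $B_\rho$. There is $C_2$, independent of $\delta$ and $n$, such that $\varphi(x)+C_2(t+2\delta)$ is a supersolution of \eqref{pen} for $-2\delta\le t\le\delta$, provided $\delta$ is small. We can therefore fix $\delta$ so that
\[
U_n\le a+3C_2\delta<\min f\qquad\text{for }|x|\ge\rho\,,\ t\le\delta\,.
\]
A subsequence of $U_n$ converges locally uniformly outside $K$ to a parabolic function $U$, with $a\le U\le b$. Define $w:=U$ for $t\le\delta$ and $w:=a$ for $t>\delta$. Because $U\ge a$, the function $w$ is upper semicontinuous and subparabolic in $\Omega$. By construction $\limsup w\le f$ on $\partial\Omega$, so that $w\le\uH f$.

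The functions $z_n:=(b-U_n)/(b-a)\in[0,1]$ satisfy
\[
\partial_tz_n=\dive(mU_n^{m-1}\nabla z_n)-V_nz_n\,,
\]
and they tend to zero uniformly on $K$. Lemma \ref{lem-lin}, applied in $Q_\delta$ with arbitrary $\eta$, shows that $w(\xi)\to b$ as $\Omega\ni\xi\to0$. Letting $b\to f(0)$ proves (b).

For (c), take $a>\max f$ and $f(0)<b<a$, and use the subsolution $\varphi(x)-C_2(t+2\delta)$. The same construction gives a superparabolic $w$ with $\liminf w>f$ on $\partial\Omega$, which tends to $b$ at the origin.

\smallskip
\noindent\textbf{Necessity of \eqref{W}.} Suppose that $\sum_kw_k(\beta)<\infty$ for some $\beta$. Let $\{a,b\}=\{d,2d\}$, in either order. For $U=U[V;a,b]$, the coefficient $A=mU^{m-1}$ lies between $md^{m-1}$ and $2^{m-1}md^{m-1}$. Duhamel's formula and \eqref{aronson}, after a rescaling of time, give
\begin{equation}\label{duh}
|U-a|\le C\,\Gamma_\alpha*\mu\,,\qquad\alpha=C(N,m)\,d^{m-1}.
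\end{equation}
We fix $d$ so small that $1/(8\alpha)\ge2\beta$. From now on constants may depend on $d$ and $\beta$.

Let $\rho:=\tau_{k_0}$, with $k_0$ to be chosen, and $K:=E\cap\overline Q_\rho$. Take $V_n$ shrinking to $K$ such that $U_n:=U[V_n;a,b]\to b$ uniformly on $K$. For $-2\tau_k\le t\le-\tau_k$ we have $\Gamma_\alpha(y,-t)\le C\tau_k^{-N/2}e^{-2\beta|y|^2/\tau_k}$. Therefore, by \eqref{duh} and the semigroup property, for $J>k_0$ and $n$ large,
\begin{align*}
\int_{\R^N}|U_n(x,-\tau_J)-a|\,\Gamma_\alpha(x,\tau_J)\rd x&\le C\iint_{\{t<-\tau_J\}}\Gamma_\alpha(y,-t)\,\mu_n\rd y\rd t\\
&\le C\sum_{k=k_0}^J\sum_{j=1}^\infty\frac{e^{-2\beta j}}{\tau_k^{N/2}}\,\mu_n\big(S(\sqrt{j\tau_k},\tau_k)\big)\,.
\end{align*}
By \eqref{local-heat} the masses $|\mu_n|$ are bounded, and the upper limit of the right-hand side is at most $C\sum_{k\ge k_0}w_k(\beta)$. The kernel $\Gamma_\alpha(\cdot,\tau_J)$ gives a fixed positive mass to $B_{\sqrt{\tau_J}}$. Hence, if $k_0$ is large, Fatou's lemma provides for each $J>k_0$ a point $\xi_J=(x_J,-\tau_J)$ with
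\[
|x_J|^2\le\tau_J\,,\qquad\liminf_{n\to\infty}|U_n(\xi_J)-a|<\frac d4\,.
\]
Since $|U_n-a|\to d$ on $K$, we have $\xi_J\notin K$. Thus $\xi_J\in\Omega$ for large $J$, and $\xi_J\to0$.

Let $a=d$ and $b=2d$. Take a continuous $f$ with $0<f\le f(0)=3d/2$ and $f<d$ outside $Q_\rho$. For large $n$ the supersolution $U_n$ exceeds $f$ on $\partial\Omega$. Hence $\oH f(\xi_J)\le5d/4$, and (b) fails.

Let $a=2d$ and $b=d$. Take a continuous $f$ with $f\ge f(0)=3d/2$ and $f\ge2d$ outside $Q_\rho$. For large $n$ the subsolution $U_n$ lies below $f$ on $\partial\Omega$. Hence $\uH f(\xi_J)\ge7d/4$, and (c) fails. \qed

\subsection{Proof of Theorem \ref{thm-nonneg}}\mbox{}

\smallskip
\noindent\textbf{Sufficiency.} Assume \eqref{W} and \eqref{P}, and let $f\ge0$. Since $\oH f\le\oH(f+\varepsilon)$, Theorem \ref{thm-pos} gives $\limsup_{\xi\to0}\oH f\le f(0)$. For the lower bound we may assume that $f(0)>0$.

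Let $0<\lambda<f(0)$, and choose $\rho$ so that $f>\lambda$ on $\partial\Omega\cap\overline Q_\rho$. Let $K$ be as in \eqref{defK}. By Lemma \ref{lem-pot}(ii), if $\delta<\rho/2$ is small then $\RK_K^\lambda=0$ for $|x|\ge\rho$, $t\le\delta$. The function $w:=\RK_K^\lambda\,\chi_{\{t\le\delta\}}$ is subparabolic in $\Omega$, does not exceed $\lambda$ and vanishes outside $Q_\rho$. Therefore $w\le\uH f$.

By \eqref{P}, there is a compact $K'\subset K\cap\{t<0\}$ with $\RK_{K'}^\lambda(0)>0$. This potential is continuous near the origin. So there are $\rho'\le\delta$ and $c>0$ such that an exact sequence $U_n$ for $(K,\lambda)$ satisfies
\[
U_n\ge\RK_K^\lambda\ge\RK_{K'}^\lambda\ge c\qquad\text{in }Q_{\rho'}\,.
\]
The coefficients $mU_n^{m-1}$ are thus bounded above and below in $Q_{\rho'}$, uniformly in $n$. The subsolutions $z_n:=1-U_n/b_n$ satisfy $z_n\le1-\lambda/b_n\to0$ on $K$. By Lemma \ref{lem-lin}, $w(\xi)\to\lambda$ as $\xi\to0$. Letting $\lambda\to f(0)$ we conclude that the origin is regular.

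\smallskip
\noindent\textbf{Necessity.} If \eqref{W} fails, the required datum was constructed in the previous proof. Suppose that \eqref{P} fails. Then there are $\lambda,\rho>0$ such that $\RK^\lambda_{K'}(0)=0$ for every compact subset $K'$ of $K\cap\{t<0\}$, where now $K:=E\cap\overline Q_\rho$. Take a continuous $f$ with $0\le f\le f(0)=\lambda$ and $f=0$ outside $Q_\rho$. Every admissible function for $(K,\lambda)$ exceeds $f$ on $\partial\Omega$, so that $\oH f\le\RK_K^\lambda$.

Let $U_n=U[V_n;a_n,b_n]$ be exact for $(K,\lambda)$, and fix $s\in(0,\rho)$. Let $\chi(t)$ be a cutoff equal to $1$ for $t\le-s$ and to $0$ for $t\ge-s/2$. The sequence $U_n':=U[\chi V_n;a_n,b_n]$ is subordinate to $(K\cap\{t\le-s/2\},\lambda)$, whence $U_n'(0)\to0$. Moreover $U'_n=U_n$ at time $-s$, and afterwards $U_n'$ lies above the solution of the PME with datum $U_n(\cdot,-s)$. Applying \eqref{AC} to the latter and letting $n\to\infty$, we get
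\[
\int_{B_r}\RK_K^\lambda(x,-s)\rd x\le C\,r^\kappa\,s^{-\frac1{m-1}}\qquad\forall r>0\,.
\]
Since $\kappa>N$, there is $x_s\in B_s$ with $\RK_K^\lambda(x_s,-s)<\lambda/2$. The point $(x_s,-s)$ belongs to $Q_\rho\setminus K\subset\Omega$. Letting $s\to0$ we obtain $\liminf_{\xi\to0}\oH f\le\lambda/2<f(0)$. \qed

\section{On some special domains}\label{sec-ex}

\subsection{Domains of revolution and cylinders}
\begin{proof}[Proof of Corollary \ref{cor-pet}]
The set $E\cap S(r,\tau_k)$ is empty for $r<\psi_k$. For $r\ge\psi_k$ it contains a horizontal annulus, so its capacity lies between $c\,(r^N-\psi_k^N)$ and $C(r+\sqrt{\tau_k})^N$. Choosing $r=\psi_k+\sqrt{\tau_k}$ for the lower bound, we find
\[
c(\beta)\,e^{-2\beta\psi_k^2/\tau_k}\le w_k(\beta)\le C(\beta)\,e^{-\beta\psi_k^2/(2\tau_k)}.
\]
The first assertion follows from Theorem \ref{thm-pos}.

If $\psi_k^2/\tau_k\to0$ along a subsequence, then \eqref{W} holds, and the choice $r=2\psi_k$ gives $\Th=\infty$. The origin is then regular by Theorems \ref{thm-nonneg} and \ref{thm-cap}. Otherwise $|x|^2\ge-ct$ at all points of $E\cap\{t<0\}$ near the origin. By Lemma \ref{lem-pot}(i)--(ii), condition \eqref{P} then fails for small $\lambda$.
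\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cyl}]
By \eqref{W}, $w_k(1)>k^{-2}$ for infinitely many $k$. The radii larger than $r_k:=k\sqrt{\tau_k}$ contribute at most $Ce^{-k^2/2}$ to $w_k(1)$. Hence $\tcap(E\cap S(r_k,\tau_k))\ge k^{-2}\tau_k^{N/2}$ for infinitely many $k$. Near $t=0$ the set $E$ is invariant under time translations, so the same bound holds for $E\cap S(r_k,\sqrt{\tau_k})$. It follows that
\[
\Th\ge\lim_{k\to\infty}\tau_k^{-1/2}\,k^{-2-(N+2)(m-1)}=\infty\,,
\]
and Theorem \ref{thm-cap} applies.
\end{proof}

\subsection{Thermal capacity does not suffice for large $m$}
We construct sets whose two capacities are not comparable. They consist of horizontal plates arranged in a Cantor-like fashion; compare the examples for the heat equation in \cite{KW}.

\begin{proof}[Proof of Proposition \ref{prop-ex}]
Fix $n\ge2$. Starting from $[0,1]$, remove $n$ times from each interval the open middle portion of relative length $1/n$. The intervals of generation $k$ have length $\ell_k=2^{-k}(1-1/n)^k$. Label those of generation $n$ as $I_w$, $w\in\{0,1\}^n$, in the usual way. Their total length is at least $1/4$. Put
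\[
G_w:=I_w\times[0,1]^{N-1},\qquad t_w:=\sum_{k=1}^nw_k\,\ell_{k-1}^2\,,\qquad K_n:=\bigcup_{w_1+\dots+w_n\ge n/2}G_w\times\{t_w\}\,.
\]
If $w$ and $w'$ first differ at the place $k$, and $w_k=1$, then
\begin{equation}\label{sep}
\tfrac23\,\ell_{k-1}^2\le t_w-t_{w'}\le\tfrac43\,\ell_{k-1}^2\,,\qquad\operatorname{dist}(G_w,G_{w'})\ge\ell_{k-1}/n\,.
\end{equation}

\noindent\textbf{The thermal capacity is small.} Let $\sigma$ be the sum of the Lebesgue measures on all the $2^n$ plates $G_w\times\{t_w\}$, so that $|\sigma|\le1$. Fix $w$ and a place $k$ with $w_k=1$. The intervals $I_{w'}$ in \eqref{sep} have total length at least $\ell_{k-1}/8$, and they lie within distance $\ell_{k-1}$ of each point of $I_w$. Their plates thus contribute at least $c(N)$ to $\Gamma_1*\sigma$ on $G_w\times\{t_w\}$. Summing over $k$, we get $\Gamma_1*\sigma\ge cn$ on $K_n$. Integration against the backward equilibrium measure of $K_n$ gives
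\begin{equation}\label{small}
\tcap(K_n)\le C/n\,.
\end{equation}

\noindent\textbf{The nonlinear capacity is larger.} Define $\lambda_n$ by $C_*\lambda_n^{m-1}=3/(4n^2)$. By \eqref{sep} and Lemma \ref{lem-pot}(ii), $\RK_{K_n}^{\lambda_n}$ vanishes on $G_w\times(-\infty,t_w)$ for every $w$. Let $U_j$ be exact for $(K_n,\lambda_n)$. For a plate of $K_n$, a cutoff $0\le\varphi\le1$ supported in the interior of $G_w$, and $s>0$, we have
\[
\mu_j(G_w\times\R)\ge\int\varphi\,\big(U_j(x,t_w)-U_j(x,t_w-s)\big)\rd x-s\,b_j^m\,\|\Delta\varphi\|_{L^1}\,.
\]
Let $j\to\infty$, then $s\to0$, then $\varphi\to\chi_{G_w}$. The sets $G_w$ are disjoint and at least half of them occur in $K_n$. Hence
\begin{equation}\label{large}
\pcap_\lambda(K_n)\ge\lambda_n/8=c\,n^{-\frac2{m-1}}\qquad\forall\lambda\ge\lambda_n\,.
\end{equation}

\noindent\textbf{The domain.} Let $s_n:=8^{-n}$ and $r_n^2:=s_n\,n^{1-m}$. Let $\widetilde K_n$ be the image of $K_n$ under the map $(x,t)\mapsto(r_n(x+e_1),\,r_n^2t-\frac32s_n)$, which multiplies both capacities by $r_n^N$. For $n\ge n_0$ the set $\widetilde K_n$ lies in $S(\sqrt{N+3}\,r_n,s_n)\cap\{|x|\ge r_n\}$. We take
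\[
\Omega:=\{|x|^2<-t<1\}\setminus\bigcup_{n\ge n_0}\widetilde K_n\,.
\]
Condition \eqref{W} holds, since it holds for the paraboloid. By \eqref{large}, $\Theta_\lambda\ge\lim_nc\,n^{m-3}=\infty$ for every $\lambda$. So the origin is regular by Theorems \ref{thm-nonneg} and \ref{thm-cap}.

It remains to bound the quantity which defines $\Th$. For $r\ge\sqrt\tau$ it is bounded because $\tcap(S(r,\tau))\le Cr^N$. For $r<\sqrt\tau$ and $\tau$ small, the set $E\cap S(r,\tau)$ is either empty or contained in a single $\widetilde K_n$, with $\tau\le2s_n$ and $r\ge r_n$. By \eqref{small}, the quantity is then at most $2s_nr_n^{-2}(C/n)^{m-1}\le C$.
\end{proof}

\section{Open problems}\label{sec-open}
Our results leave the following questions unanswered.
\begin{itemize}
\item \textit{The range $2\le m\le3$:} Decide whether \eqref{P} is equivalent to $\Th=\infty$. A bound $\pcap_\lambda\le\varepsilon(\lambda)\tcap$, with $\varepsilon(\lambda)\to0$ as $\lambda\to0$, would be enough.
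\item \textit{Resolutivity:} Prove that $\uH f=\oH f$ for every continuous $f\ge0$ on every bounded open set, as is done in \cite{AP} for the $p$-parabolic equation.
\item \textit{Signed data and fast diffusion:} Find the condition which replaces \eqref{P} for data that change sign, and for $m<1$, where potentials may vanish in finite time.
\end{itemize}

\end{document}
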